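\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[letterpaper,text={6.5in,9in},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Exact Localised Dihedral Patterns Near a Turing Instability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Hill, Bramburger and Lloyd constructed localised dihedral patterns in finite angular truncations of planar reaction-diffusion systems near a Turing instability. They conjectured that the untruncated systems have such solutions for all small values of the bifurcation parameter $\mu>0$. We prove this under their hypotheses, for any number of components. For every $m$ divisible by $2$ or $3$, a branch of exponentially localised solutions with symmetry group exactly $\D_m$ bifurcates from the homogeneous state. This includes the localised hexagons of the Swift--Hohenberg equation. The solutions have amplitude of order $\mu$, the smallest possible for a localised solution, and we determine their profile up to a uniform error $\mathcal O(\mu^{3/2})$. They are limits of Galerkin solutions, which we construct for all truncation orders above a constant multiple of $\mu^{-1/2}$. The main step is to find a non-degenerate, fully localised solution of the hexagon amplitude equations, for which we use the FKG inequality on a tree. The proofs are not computer-assisted.
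\end{abstract}

\section{Introduction}

This paper concerns stationary patches of cellular pattern that are surrounded on all sides by a homogeneous state, close to a Turing instability of that state. The standard model is the Swift--Hohenberg equation (SHE)
\begin{equation}\label{SH}
u_t=-(1+\Delta)^2u-\mu u+\gamma u^2-u^3,\qquad x\in\R^2,
\end{equation}
and the same patches are seen in reaction-diffusion (RD) systems
\begin{equation}\label{RDt}
\bu_t=\mathbf D\Delta\bu-\mathbf f(\bu,\mu).
\end{equation}
The computations of Lloyd et al.\ \cite{LSAC} indicate that hexagon patches in \eqref{SH} emerge from $u=0$ at $\mu=0$. We refer to \cite{BHL} for a survey of the theory and its applications.

Existence proofs near onset have relied on treating one spatial variable as time. This works for planar hexagon fronts \cite{DSSS,HJ} and for axisymmetric spots and rings \cite{Sch,LS,MS}. Hill, Bramburger and Lloyd \cite{HBL} extended the radial method to patterns with dihedral symmetry by retaining $N$ angular Fourier modes. They showed that each non-degenerate root of an algebraic matching equation gives a localised solution of the truncated system for $0<\mu<\mu_0(N)$. Their analysis forces $\mu_0(N)\to0$ as $N\to\infty$. In the conclusion of \cite{HBL} they conjectured that the full system has localised dihedral solutions for all small $\mu>0$, which bifurcate from the Turing point and arise in the limit $N\to\infty$. Later work treated truncated dihedral rings \cite{HBL2} and derived formal amplitude equations with an axisymmetric envelope \cite{HL}.

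For the untruncated SHE, non-radial localised solutions have been established with computer assistance: at particular parameter values by Cadiot, Lessard and Nave \cite{CLN} and Blanco and Cadiot \cite{BC}, and along a compact arc with two folds by Xie, Wu and Xie \cite{XWX}. These results stay away from $\mu=0$. In a related variational problem with nonlinearity $|u|^{p-2}u$, Lenzmann and Weth \cite{LW} showed that ground states are non-radial near the corresponding threshold, for a range of $p$. To our knowledge, no branch of non-radial localised solutions has been shown to bifurcate from the Turing point of \eqref{SH} or \eqref{RDt}.

Here we construct such branches. We look for patches of amplitude $\mu$ and width $\mu^{-1/2}$. On these scales the formal leading-order problem is the quadratic part of the classical hexagon amplitude system \cite[Chapter 9]{Hoyle}, in which each of three amplitudes diffuses in one direction only. There are two difficulties. First, the linear part of the PDE is nearly singular on a whole circle of wave vectors. We control this using the transversality of the circles that meet in a three-wave resonance. Second, \eqref{RDt} has no variational structure in general, and our persistence argument needs a \emph{non-degenerate} solution of the amplitude system. That system does not reduce to a radial ODE, so oscillation theory is unavailable.

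To resolve the second difficulty, we iterate the amplitude system in Fourier space, which produces a mixture of Gaussian measures on a binary tree. The mixing variables satisfy the FKG inequality. This observation is due, in the setting of random surfaces, to Buchholz \cite{Buch} and Sellke \cite{Sel}, and Lemma~\ref{lem:FKG} is a variant of the inequalities in \cite{Sel}. It makes the iteration monotone and, together with a scaling identity, yields a spectral gap for the linearisation. Scaling identities play a similar part in other non-degeneracy proofs, such as \cite{FL}. Gaussian mixtures have also been used, in a different way, for a radial quadratic system in \cite{CW}.

One limitation remains. If $m$ is coprime to $6$, we obtain non-radial $\D_m$-invariant solutions, but their full symmetry groups are larger than $\D_m$. We do not decide whether solutions with symmetry group exactly $\D_m$ exist in that case.

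Section~\ref{s:results} states the hypotheses and results. Section~\ref{s:full} shows that a non-degenerate solution of the amplitude system gives localised solutions of the RD system. Section~\ref{s:amp}, which is independent of Section~\ref{s:full}, constructs that solution. Section~\ref{s:conc} discusses open questions.

\section{Main Results}\label{s:results}

Let $\bu$ take values in $\R^\nu$, $\nu\ge2$, let $\mathbf D$ be invertible, and let $\mathbf f\in C^3$ satisfy $\mathbf f(0,\mu)=0$. After multiplication by $\mathbf D^{-1}$, steady states of \eqref{RDt} solve
\begin{equation}\label{RD}
\Delta\bu=\bM(\mu)\bu+\bg(\bu,\mu),\qquad \bg(\bu,\mu)=\bQ(\bu,\bu)+\br(\bu,\mu),\qquad x\in\R^2.
\end{equation}
Here $\bM(\mu)=\bM_1+\mu\bM_2+\mathcal O(\mu^2)$, the map $\bQ$ is symmetric and bilinear, and
\begin{equation}\label{rem}
|\br|+|\bu|\,|D_{\bu}\br|\le C(|\bu|+|\mu|)|\bu|^2\qquad\text{for }|\bu|,|\mu|\le 1.
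\end{equation}

\begin{hyp}[Turing instability]\label{h1}
The only eigenvalue of $\bM_1$ in $(-\infty,0]$ is $-k_c^2$, where $k_c>0$. It is algebraically double and geometrically simple. We fix $U_0,U_1,U_1^*\in\R^\nu$ with
\[
(\bM_1+k_c^2)U_0=0,\qquad(\bM_1+k_c^2)U_1=k_c^2U_0,\qquad(\bM_1^T+k_c^2)U_1^*=0,\qquad\langle U_1^*,U_1\rangle=1.
\]
\end{hyp}

\begin{hyp}[Non-degeneracy]\label{h2}
We have $c_0:=-\frac14\langle U_1^*,\bM_2U_0\rangle>0$ and $\gamma:=\langle U_1^*,\bQ(U_0,U_0)\rangle\ne0$.
\end{hyp}

For $\nu=2$ these are the hypotheses of \cite{HBL}, up to the sign of $\gamma$. The SHE with $\gamma\neq0$ satisfies them with $\bu=(u,(1+\Delta)u)$, $k_c=1$ and $c_0=\frac14$.

We use the convention $u(x)=\int\hat u(\xi)e^{i\xi\cdot x}\rd\xi$, so that $\widehat{uv}=\hat u*\hat v$ and $\|u\|_\infty\le\|\hat u\|_1$. Let $k_1,k_2,k_3$ be the unit vectors at angles $0$, $2\pi/3$, $4\pi/3$, with indices taken modulo $3$. Let $k_j^\perp$ be the rotation of $k_j$ through $\pi/2$, and put $\partial_j=k_j\cdot\nabla$. The amplitude system is
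\begin{equation}\label{amp}
(1-\partial_j^2)A_j=\overline{A_{j+1}A_{j+2}},\qquad X\in\R^2,\quad j=1,2,3.
\end{equation}
We write $\mathcal H$ for the space of complex triples $B$ with $B_j,\partial_jB_j\in L^2(\R^2)$.

\begin{thm}\label{thm:amp}
System \eqref{amp} has a solution $A_j(X)=\mathcal A(k_j\cdot X,k_j^\perp\cdot X)$, where $\mathcal A$ is positive and even in each variable, and $0<\hat A_j(\xi)\le Ce^{-b|\xi|}$ for some $b>0$. This solution is non-degenerate: if $B\in\mathcal H$ solves
\begin{equation}\label{lin}
(1-\partial_j^2)B_j=\overline{A_{j+1}B_{j+2}+A_{j+2}B_{j+1}},\qquad j=1,2,3,
\end{equation}
then there are $v\in\R^2$ and $t,c_j\in\R$, with $c_1+c_2+c_3=0$, such that
\begin{equation}\label{ker}
B_j=v\cdot\nabla A_j+ic_jA_j+it\,(k_j^\perp\cdot X)A_j .
\end{equation}
\end{thm}

The three terms in \eqref{ker} correspond to translating the envelope, translating the lattice and rotating the lattice. The solution is the limit of the explicit iteration \eqref{iter}, and it does not depend on the RD system.

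Let $\D_m$ be the group generated by the rotation $R_m$ through $2\pi/m$ and the reflection $\kappa$ in the horizontal axis. For $m$ divisible by $2$ or $3$, put $d=\gcd(m,6)$ and
\[
(\varphi_1,\varphi_2,\varphi_3)=\begin{cases}(0,0,0),&d=6,\\ (\frac{2\pi}3,\frac{2\pi}3,\frac{2\pi}3),&d=3,\\ (0,\pi,\pi),&d=2.\end{cases}
\]
These phases place the origin at a peak of the hexagonal lattice, at the centre of a triangle of peaks, or midway between two peaks, respectively.

\begin{thm}\label{thm:main}
Assume Hypotheses~\ref{h1} and \ref{h2}. Let $m$ be divisible by $2$ or $3$, and let $0<\beta<1$. There are $\mu_0,C>0$ and a $C^1$ curve $(0,\mu_0)\ni\mu\mapsto\bu_\mu\in H^2(\R^2,\R^\nu)$ of solutions of \eqref{RD} with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Uniformly in $x\in\R^2$,
\[
\bu_\mu(x)=\frac{4c_0\mu}{\gamma}\sum_{l=0}^{m/d-1}\sum_{j=1}^3A_j\big(\sqrt{c_0\mu}\,R_m^lx\big)\cos\big(k_c\,k_j\cdot R_m^lx+\varphi_j\big)\,U_0+\mathcal O(\mu^{3/2}).
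\]
\item $|\bu_\mu(x)|\le C\mu\exp(-\beta\sqrt{c_0\mu}\,|x|)$.
\item The group of Euclidean motions that preserve $\bu_\mu$ is exactly $\D_m$.
\item The linearisation of \eqref{RD} at $\bu_\mu$ is invertible from $\D_m$-invariant functions in $H^2$ to $\D_m$-invariant functions in $L^2$.
\end{enumerate}
Moreover, every non-zero $H^2$ solution of \eqref{RD} with $0<\mu<\mu_0$ satisfies $\|\bu\|_\infty\ge\mu/C$.
\end{thm}

The cases $m=6,3,2$ are hexagonal, triangular and rhombic patches. For other $m$ the pattern superposes $m/d$ rotated lattices; for example, $m=12$ gives a localised twelve-fold quasipattern. Since $\D_m\subset\D_{6m}$, the theorem gives non-radial, localised, $\D_m$-invariant solutions for \emph{every} $m\ge1$ and all small $\mu>0$.

Our last result concerns the limit $N\to\infty$. Let $P_N$ be the orthogonal projection onto the angular modes $e^{in\theta}$ with $|n|\le mN$. The Galerkin system of \cite{HBL} is
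\begin{equation}\label{Gal}
\Delta\bu=\bM(\mu)\bu+P_N\bg(\bu,\mu),\qquad\bu=P_N\bu,\qquad\bu\text{ is $\D_m$-invariant}.
\end{equation}

\begin{thm}\label{thm:gal}
In the setting of Theorem~\ref{thm:main}, after decreasing $\mu_0$, there is $N_*$ such that \eqref{Gal} has a non-zero solution $\bu_\mu^N\in H^2$ whenever $0<\mu<\mu_0$ and $N\ge N_*\mu^{-1/2}$. For each fixed $\mu$, we have $\bu^N_\mu\to\bu_\mu$ in $H^2$ as $N\to\infty$.
\end{thm}

\begin{rmk}
The solutions in \cite{HBL} have $N$ fixed and amplitude of order $\mu^{1/2}$, whereas ours have amplitude of order $\mu$. The two scalings are compatible. For large $N$ the coefficients in \cite{HBL} have size $\mu^{1/2}/N$, which is of order $\mu$ when $N\sim\mu^{-1/2}$.
\end{rmk}

\section{Localised Solutions to the Full System}\label{s:full}

In this section we deduce Theorems~\ref{thm:main} and \ref{thm:gal} from Theorem~\ref{thm:amp}. Rescaling $x$ divides $\bM_1$, $c_0$ and $\gamma$ by $k_c^2$ and leaves the statements unchanged, so we take $k_c=1$. We set
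\[
\eps=\sqrt{c_0\mu},\qquad W(\xi)=\Big(1+\frac{(|\xi|^2-1)^2}{4\eps^2}\Big)^{1/2},\qquad\|u\|_\eps=\eps^{-1}\|W\hat u\|_2 .
\]
For each $\eps$ this is an equivalent norm on $H^2$. Throughout, $\eps$ is small and constants do not depend on it. With $\langle s\rangle=(1+|s|^2)^{1/2}$, we have for $|k|=1$
\begin{equation}\label{Wloc}
W(k+\eps\eta)^2=1+\big(k\cdot\eta+\tfrac\eps2|\eta|^2\big)^2=\langle k\cdot\eta\rangle^2+\mathcal O(\eps\langle\eta\rangle^4).
\end{equation}
We shall also use the following identity, valid for unit vectors $k,k'$ at an angle $\pi/3$ or $2\pi/3$:
\begin{equation}\label{cross}
\int_{\R^2}\frac{\rd\eta}{\langle k\cdot\eta\rangle^2\langle k'\cdot(\eta'-\eta)\rangle^2}=\frac{2\pi^2}{\sqrt3}\qquad\text{for all }\eta'\in\R^2.
\end{equation}

\subsection{Linear and Bilinear Estimates}

For $a\in\R^2$, put $\sigma=(\xi+ia)\cdot(\xi+ia)-1$ and $\mathcal R_a(\xi)=-(1+\sigma+\bM(\mu))^{-1}$. Then $\mathcal R:=\mathcal R_0$ is the symbol of $(\Delta-\bM(\mu))^{-1}$. We identify multipliers with their symbols.

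\begin{lem}\label{lem:res}
For $|a|\le\beta\eps$, the quantity $|\sigma^2+4\eps^2|$ is comparable to $\eps^2W^2$, and
\[
\Big|\mathcal R_a(\xi)-\frac{U_0U_1^{*T}}{\sigma^2+4\eps^2}\Big|\le\frac C{\eps W}.
\]
\end{lem}

\begin{proof}
Put $w=\eps W$. We have $\sigma\pm2i\eps=(|\xi|^2-1-|a|^2)+2i(a\cdot\xi\pm\eps)$. If $|\xi|\le\beta^{-1/2}$, then $|a\cdot\xi\pm\eps|\ge(1-\sqrt\beta)\eps$. Otherwise the real part is comparable to $w$. Hence both factors of $\sigma^2+4\eps^2$ have modulus comparable to $w$.

Let $h\ne0$ be the determinant of $1+\bM_1$ on the spectral complement of the Jordan block. Then $\det(1+\sigma+\bM_1)=h\sigma^2+\mathcal O(\sigma^3)$, and the adjugate of $1+\bM_1$ is $-hU_0U_1^{*T}$. By Jacobi's formula, the $\mu$-derivative of $\det(1+\bM(\mu))$ at $0$ is $-h\langle U_1^*,\bM_2U_0\rangle=4hc_0$. So, for small $w$,
\[
\det(1+\sigma+\bM(\mu))=h(\sigma^2+4\eps^2)+\mathcal O(w^3),\qquad\operatorname{adj}(1+\sigma+\bM(\mu))=-hU_0U_1^{*T}+\mathcal O(w),
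\]
which gives the estimate. If $w$ is bounded away from zero, Hypothesis~\ref{h1} keeps $-(1+\sigma)$ away from the spectrum of $\bM(\mu)$, and both terms are $\mathcal O(1/w)$.
\end{proof}

In particular,
\begin{equation}\label{split}
\mathcal R=\Gamma+\mathcal S,\qquad\Gamma=\frac{U_0U_1^{*T}}{4\eps^2W^2},\qquad|\mathcal S|\le\frac C{\eps W},
\end{equation}
and therefore
\begin{equation}\label{GS}
\|\Gamma F\|_\eps\le C\eps^{-3}\|F\|_2,\qquad\|\mathcal SF\|_\eps\le C\eps^{-2}\|F\|_2 .
\end{equation}
Polar coordinates give $\int W^{-2}\le C\eps$. Hence $W^{-1}$ and $W^{-2}$ have $L^2$ norm at most $C\eps^{1/2}$, and
\begin{equation}\label{emb}
\|u\|_2\le C\eps\|u\|_\eps,\qquad\|\hat u\|_1\le C\eps^{3/2}\|u\|_\eps .
\end{equation}

\begin{lem}\label{lem:prod}
Let $h_\eps=W^{-2}*W^{-2}$. Then $h_\eps\le C\eps^2W^2$, and $\eps^{-2}h_\eps(\zeta)\to4\pi^2/\sqrt3$ as $(\eps,|\zeta|)\to(0,1)$. Moreover,
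\begin{equation}\label{prod}
\|W^{-1}\widehat{uv}\|_2\le C\eps^3\|u\|_\eps\|v\|_\eps,\qquad\|W^{-2}\widehat{uv}\|_1\le C\eps^4\|u\|_\eps\|v\|_\eps .
\end{equation}
\end{lem}

\begin{proof}
Let $\Omega=\{\frac12\le|\zeta|\le\frac32\}$. Outside $\Omega$ we have $W^{-1}\le C\eps$ and $h_\eps\le C\eps$, so $h_\eps\le C\eps^3W^2$.

For $\zeta\in\Omega$, put $y_1=|\xi|^2-1$ and $y_2=|\zeta-\xi|^2-1$ in the convolution integral. Fix a small absolute constant $c$. The region $\max|y_i|\ge c$ contributes $\mathcal O(\eps^3)$. On the remaining region the map $\xi\mapsto(y_1,y_2)$ is two-to-one, and its Jacobian $4|\xi\wedge\zeta|$ is bounded below. The Jacobian equals $2\sqrt3$ when $y_1=y_2=0$ and $|\zeta|=1$. Since $(1+y^2/4\eps^2)^{-1}$ has integral $2\pi\eps$ and concentrates at $y=0$, we obtain $h_\eps\le C\eps^2$ on $\Omega$, and the limit $2(2\pi)^2/(2\sqrt3)$.

Put $F=W|\hat u|$ and $G=W|\hat v|$. By Cauchy--Schwarz, $|\widehat{uv}|^2\le h_\eps\cdot(F^2*G^2)$, which gives the first bound in \eqref{prod}. For the second we must show that
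\[
\iint\frac{F(\xi)G(\eta)}{W(\xi)W(\eta)W(\xi+\eta)^2}\rd\xi\rd\eta\le C\eps^2\|F\|_2\|G\|_2 .
\]
On $\Omega\times\Omega$, apply Cauchy--Schwarz to the factors $F(\xi)/(W(\eta)W(\xi+\eta))$ and $G(\eta)/(W(\xi)W(\xi+\eta))$. This gives the constant $\sup_\Omega h_\eps\le C\eps^2$. Elsewhere $W(\xi)^{-1}W(\eta)^{-1}\le C\eps$, and we use Young's inequality with $\|W^{-2}\|_1\le C\eps$.
\end{proof}

\subsection{The Approximate Solution}

Let $\Lambda$ be the set of unit vectors whose angles are multiples of $2\pi/\operatorname{lcm}(m,6)$. It is the disjoint union of $m/d$ rotated copies of the hexagon $\{\pm k_j\}$, and the stabiliser of this hexagon in $\D_m$ is $\D_d$. If $k',k''\in\Lambda$ and $|k'+k''|=1$, then $k'$, $k''$ and $k'+k''$ lie in one of these hexagons.

Call a family of functions $(B_k)_{k\in\Lambda}$ \emph{symmetric} if $B_{-k}=\overline{B_k}$ and $B_{gk}=B_k\circ g^{-1}$ for all $g\in\D_m$. A triple $B_j=B_{k_j}$ extends to a symmetric family, necessarily uniquely, if and only if
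\begin{equation}\label{sym}
\begin{gathered}
B_1\circ\kappa=B_1,\qquad B_2\circ\kappa=B_3,\\
B_j(-X)=\overline{B_j(X)}\ \text{ if }2\mid d,\qquad B_{j+1}\circ R_3=B_j\ \text{ if }3\mid d.
\end{gathered}
\end{equation}
The solution of Theorem~\ref{thm:amp} satisfies \eqref{sym}. Multiplication of the components by $e^{i\varphi_j}$ preserves both \eqref{amp} and \eqref{sym}. Let $(A_k)_{k\in\Lambda}$ be the symmetric family with $A_{k_j}=e^{i\varphi_j}A_j$. It satisfies
\begin{equation}\label{ampL}
\langle k\cdot\eta\rangle^2\hat A_k=\frac12\sum_{k'+k''=k}\hat A_{k'}*\hat A_{k''}.
\end{equation}
We define
\[
v_*(x)=\eps^2\sum_{k\in\Lambda}A_k(\eps x)e^{ik\cdot x},\qquad\hat v_*(\xi)=\sum_{k\in\Lambda}\hat A_k\Big(\frac{\xi-k}\eps\Big),\qquad\bu_*=\frac2\gamma v_*U_0 .
\]
Then $\bu_*$ is real and $\D_m$-invariant, and it is the leading term in Theorem~\ref{thm:main}(i). By \eqref{Wloc}, $\|\bu_*\|_\eps$ is bounded above and below by positive constants. Also $\|\hat\bu_*\|_1\le C\eps^2$.

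\begin{lem}\label{lem:resid}
The residual $\mathbf e=\bu_*-\Gamma\bQ(\bu_*,\bu_*)$ satisfies $\|\mathbf e\|_\eps\le C\eps$ and $\|\hat{\mathbf e}\|_1\le C\eps^3$.
\end{lem}

\begin{proof}
We have $\mathbf e=\frac2\gamma eU_0$, where
\[
W\hat e=W\hat v_*-\frac1{2W}\sum_{k',k''\in\Lambda}(\hat A_{k'}*\hat A_{k''})\Big(\frac{\xi-k'-k''}\eps\Big).
\]
By \eqref{ampL}, the terms with $k'+k''=k\in\Lambda$ combine with the $k$th term of $W\hat v_*$ to give $W^{-1}(W^2-\langle k\cdot\eta\rangle^2)\hat A_k(\eta)$, where $\xi=k+\eps\eta$. By \eqref{Wloc} this is $\mathcal O(\eps\langle\eta\rangle^4|\hat A_k(\eta)|)$. In each remaining term $|k'+k''|\ne1$, so $W(k'+k''+\eps\eta)^{-1}\le C\eps\langle\eta\rangle$. Thus $|W\hat e(\xi)|$ is bounded by finitely many terms of the form $C\eps\exp(-b|\xi-\zeta|/2\eps)$ with $\zeta\in\R^2$. Both estimates follow.
\end{proof}

\subsection{The Linearised Problem}

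Let $\mathcal X$ be the space of real $\D_m$-invariant $H^2$ functions, scalar or vector-valued according to context, with the norm $\|\cdot\|_\eps$. Define a scalar operator by $\widehat{K_\eps v}=\eps^{-2}W^{-2}\widehat{v_*v}$.

\begin{lem}\label{lem:inv}
For small $\eps$, the operator $I-K_\eps$ is invertible on $\mathcal X$, with uniformly bounded inverse. Moreover, $\|(I-P_N)K_\eps\|\to0$ as $\eps\to0$ and $N\eps\to\infty$.
\end{lem}

\begin{proof}
Let $S_k$ be the sector of points that are closer to $k$ than to any other element of $\Lambda$. Define an isometry from $(H^2,\|\cdot\|_\eps)$ into $\mathcal Y=\bigoplus_{k\in\Lambda}L^2(\R^2)$ by
\[
(J_\eps v)_k(\eta)=(\mathbf 1_{S_k}W\hat v)(k+\eps\eta).
\]
Then $J_\eps K_\eps J_\eps^*$ is an integral operator. Its $(k,k'')$ entry has kernel
\[
\frac{\mathbf 1_{S_k}(\zeta)\,\hat v_*(\zeta-\xi)\,\mathbf 1_{S_{k''}}(\xi)}{W(\zeta)W(\xi)},\qquad\zeta=k+\eps\eta,\quad\xi=k''+\eps\eta''.
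\]
As $\eps\to0$, this converges pointwise to $\hat A_{k-k''}(\eta-\eta'')/(\langle k\cdot\eta\rangle\langle k''\cdot\eta''\rangle)$ if $k-k''\in\Lambda$, and to zero otherwise. Let $K_0$ be the operator with this limiting kernel.

The squared Hilbert--Schmidt norm of $J_\eps K_\eps J_\eps^*$ is
\[
\eps^{-4}\int|\hat v_*|^2h_\eps=\sum_{k'\in\Lambda}\int\big(\mathbf 1_{S_{k'}}|\hat v_*|^2\,\eps^{-2}h_\eps\big)(k'+\eps\eta)\rd\eta\ \longrightarrow\ \frac{4\pi^2}{\sqrt3}\sum_{k'\in\Lambda}\|\hat A_{k'}\|_2^2 .
\]
Here we used Lemma~\ref{lem:prod} and dominated convergence, the integrands being at most $C\langle\eta\rangle^4e^{-2b|\eta|}$. Each $k'\in\Lambda$ has exactly two representations as $k-k''$. By \eqref{cross}, the limit is therefore the squared Hilbert--Schmidt norm of $K_0$. Pointwise convergence and convergence of the $L^2$ norms imply convergence of the kernels in $L^2$. Hence
\begin{equation}\label{conv}
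\|J_\eps K_\eps J_\eps^*-K_0\|\to0 .
\end{equation}

Let $\mathcal Y_s\subset\mathcal Y$ be the closed real subspace of elements $(\langle k\cdot\eta\rangle\hat B_k)_k$ with $(B_k)$ symmetric. It contains $J_\eps\mathcal X$ and is invariant under both operators in \eqref{conv}. If such an element lies in the kernel of $I-K_0$, then the triple $B_j=e^{-i\varphi_j}B_{k_j}$ belongs to $\mathcal H$ and satisfies \eqref{lin} and \eqref{sym}. So it has the form \eqref{ker}.

The three terms of \eqref{ker} are respectively real and odd, imaginary and even, and imaginary and odd. Each of them therefore satisfies \eqref{sym} separately. The condition $B_1\circ\kappa=B_1$ gives $t=0$. If $2\mid d$, then the real part is even and the imaginary part is odd, so $v=0$ and $c_j=0$. If $3\mid d$, then $R_3v=v$ and $c_1=c_2=c_3$, with the same conclusion.

Thus $I-K_0$ is injective on $\mathcal Y_s$, and it is invertible there because $K_0$ is compact. By \eqref{conv}, $\|v\|_\eps\le C\|(I-K_\eps)v\|_\eps$ on $\mathcal X$ for small $\eps$. Since $K_\eps$ is compact, the first claim follows.

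For the second claim, note that $P_N$ commutes with the Fourier transform and with $W$, so it is an orthogonal projection for $\|\cdot\|_\eps$. By \eqref{conv}, $K_\eps-J_\eps^*K_0J_\eps\to0$ in norm. The operator $K_0$ is a norm limit of finite-rank operators whose ranges consist of $C_c^\infty$ functions. For such a function $F$ and small $\eps$, we have $W\widehat{J_\eps^*F}=\sum_kF_k((\xi-k)/\eps)$. Differentiating in the angle gives $\|(I-P_N)J_\eps^*F\|_\eps\le C_F/(N\eps)$, and the claim follows.
\end{proof}

Define $\mathcal K\mathbf h=2\Gamma\bQ(\bu_*,\mathbf h)$ and $\mathcal L=I-\mathcal K$. Then $\mathcal K=U_0K_\eps\omega$, where $\omega(\mathbf h)=\gamma^{-1}\langle U_1^*,\bQ(U_0,\mathbf h)\rangle$. Since $\omega(U_0)=1$, we obtain
\begin{equation}\label{Linv}
\mathcal L^{-1}=I+U_0(I-K_\eps)^{-1}K_\eps\omega,\qquad\|\mathcal L^{-1}\|\le C_0\quad\text{on }\mathcal X.
\end{equation}

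\subsection{Existence and Properties of the Patches}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Existence.} Equation \eqref{RD} is equivalent to $\bu=\mathcal F(\bu)$, where
\[
\mathcal F(\bu)=\mathcal R\bg(\bu,\mu)=\Gamma\bQ(\bu,\bu)+\Gamma\br(\bu,\mu)+\mathcal S\bg(\bu,\mu).
\]
This map preserves $\mathcal X$. On bounded sets, \eqref{rem} and \eqref{emb} give
\[
\|D_\bu\br\,\mathbf h\|_2\le C\eps^4\|\mathbf h\|_\eps,\qquad\|D_\bu\bg\,\mathbf h\|_2\le C\eps^{5/2}\|\mathbf h\|_\eps .
\]
By \eqref{GS} and \eqref{prod}, there is then a fixed $r_0>0$, smaller than $\|\bu_*\|_\eps$, such that
\begin{equation}\label{DF}
\|D\mathcal F(\bu)-\mathcal K\|\le C\big(\|\bu-\bu_*\|_\eps+\eps^{1/2}\big)\le\frac1{4C_0}\qquad\text{whenever }\|\bu-\bu_*\|_\eps\le r_0 .
\end{equation}
Also $\|\br(\bu_*,\mu)\|_2\le C\eps^5$ and $\|\bg(\bu_*,\mu)\|_2\le C\eps^3$. With Lemma~\ref{lem:resid}, this gives $\|\bu_*-\mathcal F(\bu_*)\|_\eps\le C\eps$. So $\bu\mapsto\bu-\mathcal L^{-1}(\bu-\mathcal F(\bu))$ is a contraction of this ball into itself. Its unique fixed point $\bu=\bu_\mu$ satisfies
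\begin{equation}\label{close}
\|\bu-\bu_*\|_\eps\le C\eps .
\end{equation}
By \eqref{Linv} and \eqref{DF}, $I-D\mathcal F(\bu)$ is invertible, which proves (iv). The ball depends continuously on $\mu$ and contains $\bu_\mu$ in its interior. The implicit function theorem and uniqueness therefore show that $\mu\mapsto\bu_\mu$ is $C^1$.

\emph{The profile.} From \eqref{emb} and \eqref{close} we have $\|\bu\|_\infty\le C\eps^2$, $\|\bu\|_2\le C\eps$ and $\|\bu-\bu_*\|_2\le C\eps^2$. Put $\mathbf q=\bQ(\bu+\bu_*,\bu-\bu_*)$. Then
\[
\bu-\bu_*=-\mathbf e+\Gamma\mathbf q+\mathcal S\mathbf q+\mathcal S\bQ(\bu_*,\bu_*)+\mathcal R\br(\bu,\mu).
\]
We bound the $L^1$ norms of the five Fourier transforms. The first is $\mathcal O(\eps^3)$ by Lemma~\ref{lem:resid}, and so is the second by \eqref{prod}. The last three are at most
\[
C\eps^{-1/2}\|\mathbf q\|_2\le C\eps^{7/2},\qquad C\eps^{-1}\|\hat\bu_*\|_1^2\le C\eps^3,\qquad C\eps^{-3/2}\|\br\|_2\le C\eps^{7/2}.
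\]
This proves (i).

\emph{Decay.} Let $|a|=\beta\eps$ and $\bu_a=e^{a\cdot x}\bu$. By Lemma~\ref{lem:res}, the symbol of $\mathcal R$ extends holomorphically to the tube $|\operatorname{Im}\xi|\le\beta\eps$, where it is bounded by $C_1\eps^{-2}$. Hence $e^{a\cdot x}\mathcal RF=\mathcal R_a(e^{a\cdot x}F)$ whenever $F$ and $e^{a\cdot x}F$ are in $L^2$.

Write $\bg(\bu,\mu)=V(x)\bu$ with $|V|\le C|\bu|$. The $A_j$ vanish at infinity. So by (i) there is $\rho$, independent of small $\eps$, such that $|V|\le\eps^2/(2C_1)$ for $|x|\ge\rho/\eps$. Split $V=V_{\rm in}+V_{\rm out}$ at this radius. The Neumann series
\[
\bu=\sum_{n\ge0}(\mathcal RV_{\rm out})^n\mathcal RV_{\rm in}\bu
\]
converges in $L^2$, both with and without the weight $e^{a\cdot x}$. It gives $\|\bu_a\|_2\le Ce^{\beta\rho}\|\bu\|_2\le C\eps$. Therefore $\|e^{a\cdot x}\bg\|_2\le C\eps^3$ and $\|e^{a\cdot x}\br\|_2\le C\eps^5$. Since $\bu_a=\mathcal R_a(e^{a\cdot x}\bg)$, Lemma~\ref{lem:res} gives $\|\bu_a\|_\eps\le C$. Finally, $e^{a\cdot x}\bg=\bQ(\bu_a,\bu)+e^{a\cdot x}\br$, so Lemma~\ref{lem:res} and \eqref{prod} give
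\[
\|\hat\bu_a\|_1\le C\eps^2\|\bu_a\|_\eps\|\bu\|_\eps+C\eps^{-3/2}\|e^{a\cdot x}\br\|_2+C\eps^{-1/2}\|e^{a\cdot x}\bg\|_2\le C\eps^2 .
\]
Taking $a$ in the direction of $x$ proves (ii).

\emph{Symmetry.} Since $\bu_\mu$ is non-zero and decays, its symmetry group is compact and so fixes a point. That point is the origin, because the group contains $R_m$. Suppose that the group is larger than $\D_m$ along a sequence $\mu\to0$. Then it contains $R_{mq}$ for some $q\ge2$, and we may assume that $q$ is constant or tends to infinity. In either case (i) shows that $\sum_kA_k(0)e^{ik\cdot x}$ is invariant under a rotation outside $\D_m$.

No coefficient $A_k(0)$ vanishes, so this rotation permutes $\Lambda$. The rotations in $\D_m$ have index $6/d$ among the rotations that permute $\Lambda$. If $d=6$, this is already a contradiction. Otherwise the index is prime, so the sum is invariant under all rotations that permute $\Lambda$, and all $A_k(0)$ are equal. The numbers $e^{i\varphi_j}$ would then be equal and real, which is false for $d=2,3$. This proves (iii).

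\emph{The lower bound.} Any $H^2$ solution with $\|\bu\|_\infty\le1$ satisfies $\|\bu\|_2=\|\mathcal R\bg\|_2\le C\eps^{-2}\|\bu\|_\infty\|\bu\|_2$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gal}]
System \eqref{Gal} is equivalent to $\bu=P_N\mathcal F(\bu)$. By Lemma~\ref{lem:inv}, $\|(I-P_N)\mathcal K\|$ is as small as we wish when $\eps$ is small and $N\eps$ is large. Then \eqref{DF} shows that
\[
\Phi_N(\bu)=\bu-\mathcal L^{-1}(\bu-P_N\mathcal F(\bu))
\]
has Lipschitz constant at most $\frac12$ on the ball $\|\bu-\bu_*\|_\eps\le r_0$. Since $\bu_*=\frac12\mathcal K\bu_*+\mathbf e$, we have
\[
\|\bu_*-P_N\mathcal F(\bu_*)\|_\eps\le C\|(I-P_N)\mathcal K\|+C\eps ,
\]
so $\Phi_N$ maps the ball into itself. The ball does not contain $0$, so the fixed point $\bu^N_\mu$ is non-zero. Finally, $\Phi_N(\bu_\mu)-\bu_\mu=-\mathcal L^{-1}(I-P_N)\bu_\mu$. Hence $\|\bu^N_\mu-\bu_\mu\|_\eps\le2C_0\|(I-P_N)\bu_\mu\|_\eps$, which tends to zero as $N\to\infty$.
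\end{proof}

\section{Solving the Amplitude Equations}\label{s:amp}

We now prove Theorem~\ref{thm:amp}. Write $s_j=k_j\cdot\xi$ and $t_j=k_j^\perp\cdot\xi$. For real, even amplitudes, \eqref{amp} reads
\begin{equation}\label{ampF}
(1+s_j^2)\hat A_j=\hat A_{j+1}*\hat A_{j+2}.
\end{equation}

\subsection{A Correlation Inequality}

We use the FKG inequality in the following form \cite{FKG,KR}. Suppose that a positive smooth probability density $\rho$ on $(0,\infty)^r$ satisfies $\partial_{\tau_i}\partial_{\tau_j}\log\rho\ge0$ for $i\ne j$. Then any two bounded, coordinatewise increasing functions have non-negative covariance under $\rho$.

Let $V$ be a finite-dimensional Euclidean space. We call a continuous function $\Psi$ on $V$, of at most quadratic growth, \emph{monotone} if its mean under a centred Gaussian law is non-decreasing in the covariance matrix. Here matrices are ordered as quadratic forms. Convex functions of at most quadratic growth are monotone, by Jensen's inequality. Let $\mathcal P$ be the class of functions
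\[
\int(1-e^{-q'})\rd\varpi(q'),
\]
where $\varpi$ is a finite positive measure on the non-negative quadratic forms $q'$. These functions are also monotone, since the mean of $e^{-q'}$ under covariance $\Sigma$ is $\det(I+2q'\Sigma)^{-1/2}$. Both notions are preserved by composition with linear maps.

Fix linear forms $\ell_1,\dots,\ell_r$ on $V$. For a positive definite quadratic form $q$, let $\E_q$ denote expectation under the density proportional to $e^{-q}\prod_i(1+\ell_i^2)^{-1}$.

\begin{lem}\label{lem:FKG}
Let $\Psi$ be monotone.
\begin{enumerate}[label=(\alph*)]
\item For every non-negative quadratic form $q'$, we have $\E_{q+q'}\Psi\le\E_q\Psi$. Consequently, reweighting $\E_q$ by $\int e^{-q'}\rd\varpi(q')$ does not increase the mean of $\Psi$.
\item If $\psi\in\mathcal P$, or if $\psi$ is a non-negative quadratic form, then $\Cov_q(\Psi,\psi)\ge0$.
\end{enumerate}
\end{lem}

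\begin{proof}
Write $(1+\ell_i^2)^{-1}=\int_0^\infty e^{-\tau_i(1+\ell_i^2)}\rd\tau_i$, and put $q_\tau=q+\sum_i\tau_i\ell_i^2$. Given $\tau$, the law is Gaussian with covariance $\frac12q_\tau^{-1}$. The density of $\tau$ is proportional to $e^{-\sum\tau_i}(\det q_\tau)^{-1/2}$. The FKG inequality applies to it, because
\[
\partial_{\tau_i}\partial_{\tau_j}\log(\det q_\tau)^{-1/2}=\tfrac12\big(\ell_i^Tq_\tau^{-1}\ell_j\big)^2\ge0 .
\]
The conditional mean $\Phi(\tau)$ of $\Psi$ is bounded and decreasing in $\tau$. Replacing $q$ by $q+q'$ does not increase $\Phi$. It multiplies the density of $\tau$, up to normalisation, by $h(\tau)=(\det q_\tau/\det(q_\tau+q'))^{1/2}\le1$. This function is increasing, since
\[
\partial_{\tau_i}\log h=\tfrac12\ell_i^T\big(q_\tau^{-1}-(q_\tau+q')^{-1}\big)\ell_i\ge0 .
\]
Hence $\E_{q+q'}\Psi\le\E_q[h\Phi]/\E_qh\le\E_q\Phi=\E_q\Psi$.

This inequality says that $\Cov_q(\Psi,1-e^{-q'})\ge0$. Integrating against $\varpi$ gives the rest of (a), and (b) for $\psi\in\mathcal P$. For $\psi=q'$, replace $q'$ by $\lambda q'$, divide by $\lambda$ and let $\lambda\to0^+$.
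\end{proof}

\subsection{Construction of the Profile}

For $0<\delta\le1$, put $g_j^\delta(\xi)=e^{-\delta|\xi|^2}/(1+s_j^2)$. Define probability densities $p_j^n=p_j^{n,\delta}$ on $\R^2$ by
\begin{equation}\label{iter}
p_j^0\propto g_j^\delta,\qquad p_j^{n+1}\propto g_j^\delta\cdot\big(p_{j+1}^n*p_{j+2}^n\big).
\end{equation}
Each $p_j^n$ is a mixture of centred Gaussian densities. As a function of $(s_j,t_j)$, it is independent of $j$ and even in each variable.

These densities come from a tree $\mathcal T_j^n$ with coloured edges. Its root edge has colour $j$ and generation $0$. Each edge $e$ of generation $|e|<n$ has two children $e',e''$, which carry the other two colours. A \emph{flow} assigns a vector $\xi_e\in\R^2$ to each edge, subject to $\xi_e+\xi_{e'}+\xi_{e''}=0$. We give the vector space of flows the probability density proportional to
\begin{equation}\label{tree}
\prod_eg^\delta_{c(e)}(\xi_e),
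\end{equation}
where $c(e)$ is the colour of $e$. This has the form required in Lemma~\ref{lem:FKG}, with $q=\delta\sum_e|\xi_e|^2$ and linear forms $k_{c(e)}\cdot\xi_e$. Integrating inwards from the leaves shows that the root vector has density $p_j^n$.

\begin{lem}\label{lem:iter}
The densities $p_j^{n,\delta}$ are bounded and Lipschitz, uniformly in $n$ and $\delta$. There is $C$, independent of $\delta$, such that $\lim_{n\to\infty}\int|\xi|^2p_j^{n,\delta}\le C$. The limit $p_j=\lim_{\delta\to0}\lim_{n\to\infty}p_j^{n,\delta}$ exists in $L^1\cap L^\infty$.
\end{lem}

\begin{proof}
\emph{Uniform regularity.} Introduce the variables $\tau_e$ as in the proof of Lemma~\ref{lem:FKG}. Given $\tau$, the root vector has density $\pi^{-1}(\det S)^{1/2}e^{-\xi^TS\xi}$, where $\xi^TS\xi$ is the minimum of $q_\tau$ over flows with root value $\xi$. Testing with the flow $\xi_e=(-\frac12)^{|e|}\xi$ gives
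\[
S\le\Theta I,\qquad\Theta=\sum_e4^{-|e|}(1+\tau_e).
\]
Given the flow, $\tau_e$ is exponentially distributed with rate at least $1$, so $\E\tau_e^2\le2$. Generation $r$ has $2^r$ edges, so Minkowski's inequality gives $\E\Theta^2\le C$. Hence $p_j^n\le C\,\E\Theta\le C$ and $|\nabla p_j^n|\le C\,\E\Theta^{3/2}\le C$.

\emph{Monotonicity.} Integrating out the last generation of $\mathcal T_j^{n+1}$ leaves \eqref{tree} on $\mathcal T_j^n$, multiplied by $\prod_{|e|=n}(p^0_{c(e)+1}*p^0_{c(e)+2})(\xi_e)$. This factor has the form $\int e^{-q'}\rd\varpi$. By Lemma~\ref{lem:FKG}(a), $\int\Psi p_j^{n,\delta}$ is non-increasing in $n$ for every monotone $\Psi$. By the same lemma it is non-increasing in $\delta$.

\emph{Second moments.} Put $\alpha_n=\int s_j^2p_j^n$, $\alpha_n^\perp=\int t_j^2p_j^n$ and $\rho=p^n_{j+1}*p^n_{j+2}$. The mixed moments vanish by symmetry, so
\[
\int s_j^2\rho=\tfrac12(\alpha_n+3\alpha_n^\perp),\qquad\int t_j^2\rho=\tfrac12(3\alpha_n+\alpha_n^\perp).
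\]
The density $\rho$ is the law of the root vector of $\mathcal T_j^{n+1}$ when the root factor is omitted from \eqref{tree}. Restoring that factor and using Lemma~\ref{lem:FKG}(a) gives
\begin{equation}\label{m1}
\alpha_{n+1}^\perp\le\tfrac12(3\alpha_n+\alpha_n^\perp).
\end{equation}
Next, restore $(1+s_j^2)^{-1}$ first and apply the lemma to the remaining factor $e^{-\delta|\xi|^2}$. This gives
\[
\alpha_{n+1}\le\frac{\int s_j^2(1+s_j^2)^{-1}\rho}{\int(1+s_j^2)^{-1}\rho}\le\frac1{\int(1+s_j^2)^{-1}\rho}.
\]
For a centred Gaussian variable $s$ of variance $y$, we have $\E(1+s^2)^{-1}\ge c(1+y)^{-1/2}$, and the right-hand side is convex in $y$. Since $\rho$ is a Gaussian mixture, Jensen's inequality yields
\begin{equation}\label{m2}
\alpha_{n+1}\le C(1+\alpha_n+\alpha_n^\perp)^{1/2}.
\end{equation}
Both sequences are non-increasing. By \eqref{m1} and \eqref{m2}, their limits satisfy $\alpha^\perp\le3\alpha$ and $\alpha\le C(1+4\alpha)^{1/2}$. They are therefore bounded independently of $\delta$.

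\emph{Convergence.} Probability densities with uniformly bounded Lipschitz constants and second moments form a relatively compact set in $L^1\cap L^\infty$. Every $\chi\in C_c^\infty$ is a difference of two convex functions, $\chi+C|\xi|^2$ and $C|\xi|^2$. Monotonicity therefore shows that the limit point is unique, first as $n\to\infty$ and then as $\delta\to0$.
\end{proof}

Passing to the limit in \eqref{iter} gives $Z(1+s_j^2)p_j=p_{j+1}*p_{j+2}$, with $Z>0$ independent of $j$. Thus $\hat A_j=p_j/Z$ solves \eqref{ampF} and has the required symmetries. It defines an element of $\mathcal H$, because $(1+s_j^2)\hat A_j$ is bounded and $\hat A_j\in L^1$.

Each $\hat A_j$ is continuous and is largest at the origin, so it is positive near the origin. By \eqref{ampF}, positivity on a disc about the origin implies positivity on the disc of twice the radius. Hence $\hat A_j>0$ everywhere. For a Gaussian mixture $p$, Jensen's inequality gives $\int e^{i\xi\cdot X}p\ge\exp(-\frac12\int(\xi\cdot X)^2p)$. It follows that $A_j>0$ as well.

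For triples of functions of $\xi$, define
\[
\|F\|^2=\sum_j\int(1+s_j^2)|F_j|^2,\qquad\mathcal B(F,G)_j=\frac{F_{j+1}*G_{j+2}+G_{j+1}*F_{j+2}}{2(1+s_j^2)}.
\]
By \eqref{cross}, $\mathcal B(F,\cdot)$ is a Hilbert--Schmidt operator with norm at most $C\|F\|$. Equation \eqref{ampF} reads $\hat A=\mathcal B(\hat A,\hat A)$. The next lemma uses a standard type of analyticity argument for solitary waves; compare \cite{BL}.

\begin{lem}\label{lem:exp}
There is $b>0$ such that $\hat A_j(\xi)\le Ce^{-b|\xi|}$.
\end{lem}

\begin{proof}
Let $\chi_R$ be the indicator of $\{|\xi|>R\}$. For $0\le b\le1/R$ and $L>0$, put $w=\exp(b\min\{|\xi|,L\})$ and $y(b)=\|\chi_Rw\hat A\|$. The weight $w$ is submultiplicative and $\hat A$ is positive. So, pointwise, $w\hat A\le\mathcal B(w\hat A,w\hat A)$ and $w\hat A\le e\hat A+\chi_Rw\hat A$. Hence
\[
y\le\eta_R+2e\,\|\chi_R\mathcal B(\hat A,\cdot)\|\,y+Cy^2,\qquad\eta_R:=e^2\|\chi_R\hat A\|.
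\]
As $R\to\infty$, both $\eta_R$ and, by compactness, the operator norm tend to zero. For large $R$ the inequality therefore excludes the value $y=4\eta_R$. Since $y(0)\le\eta_R$ and $y$ is continuous, $y(1/R)<4\eta_R$ for every $L$. Letting $L\to\infty$ gives $e^{|\xi|/R}\hat A_j\in L^2$. The pointwise bound follows from \eqref{ampF} and Cauchy--Schwarz.
\end{proof}

\subsection{Non-degeneracy of the Profile}

From now on, $\E$ denotes expectation under the density proportional to $\hat A_1(\xi_1)\hat A_2(\xi_2)\hat A_3(\xi_3)$ on
\[
\Pi=\{\xi_1+\xi_2+\xi_3=0\}.
\]
We write $s_j=k_j\cdot\xi_j$ and $t_j=k_j^\perp\cdot\xi_j$. By \eqref{ampF}, the density of $\xi_j$ is proportional to $(1+s_j^2)\hat A_j^2$. Let $H$ be the Hilbert space of real triples $\psi=(\psi_j(\xi_j))_j$ with inner product $\langle\psi,\psi'\rangle=\sum_j\E[\psi_j\psi_j']$. Define
\[
(\mathcal M\psi)_j=\E[\psi_{j+1}+\psi_{j+2}\mid\xi_j].
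\]
Equivalently, $\hat A_j(\xi)(\mathcal M\psi)_j(\xi)=2\mathcal B(\hat A,\hat A\psi)_j(-\xi)$. The operator $\mathcal M$ is compact and self-adjoint. It preserves parity, constant triples, and triples whose components have mean zero. Expanding the squares gives
\begin{equation}\label{forms}
\langle(I+\mathcal M)\psi,\psi\rangle=\E(\psi_1+\psi_2+\psi_3)^2,\qquad\langle(2I-\mathcal M)\psi,\psi\rangle=\sum_j\E(\psi_j-\psi_{j+1})^2 .
\end{equation}
Let $H_0\subset H$ consist of the triples whose components are even and have mean zero. For $\psi\in H$, let $\psi^\circ$ denote $\psi$ with the mean subtracted from each component. Put $\varsigma_j=s_j^2/(1+s_j^2)$. This function lies in $\mathcal P$, because
\begin{equation}\label{sig}
\varsigma_j=\int_0^\infty e^{-\tau}\big(1-e^{-\tau s_j^2}\big)\rd\tau .
\end{equation}

\begin{lem}\label{lem:cov}
Let $\Psi$ be monotone on $\Pi$, and let $\psi$ have components in $\mathcal P$. Then
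\begin{equation}\label{pos}
\E\big[\Psi\cdot(\mathcal M^r\psi^\circ)_j\big]\ge0\qquad\text{for all }r\ge0\text{ and }j=1,2,3.
\end{equation}
Moreover, $\|\mathcal M^r\varsigma^\circ\|\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
Join the trees $\mathcal T_1^n,\mathcal T_2^n,\mathcal T_3^n$ by requiring that their root vectors $\xi_1,\xi_2,\xi_3$ sum to zero. Give the resulting space of flows the density \eqref{tree}, with the product over all edges, and denote expectation by $\E^{n,\delta}$. Lemma~\ref{lem:FKG} applies to this law.

\emph{Passage to the limit.} By Lemma~\ref{lem:iter}, we can choose a sequence $(n,\delta)\to(\infty,0)$ along which $p_j^{n-r,\delta}\to p_j$ in $L^1\cap L^\infty$ for each fixed $r$, and the second moments of $p_j^{n,\delta}$ are bounded. The vectors of generation at most $r$ have density proportional to
\[
\prod_{|e|<r}g^\delta_{c(e)}(\xi_e)\prod_{|e|=r}p^{n-r,\delta}_{c(e)}(\xi_e).
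\]
They are parametrised by the vectors of generation $r$, whose only constraint is that they sum to zero. We bound one factor $p$ in $L^\infty$ and the others in $L^1$, and conclude that these laws converge in total variation. Similarly, the inequality $|\xi_1|^4\le2|\xi_1|^2(|\xi_2|^2+|\xi_3|^2)$ shows that the root vectors have bounded fourth moments. So the covariance of $\Psi$ with any bounded function of the first $r$ generations converges.

In the limiting law, the root vectors are distributed according to $\E$. Given the earlier generations, the children of an edge $e$ of colour $i$ have the law of $(\xi_{i+1},\xi_{i+2})$ conditioned on $\xi_i=\xi_e$. Let $\mathcal D_j^r$ be the set of edges of generation $r$ in the $j$th tree. By induction on $r$, the conditional mean of $\sum_{e\in\mathcal D_j^r}\psi_{c(e)}(\xi_e)$ given the roots is $(\mathcal M^r\psi)_j(\xi_j)$. Therefore
\begin{equation}\label{limcov}
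\sum_{e\in\mathcal D_j^r}\Cov^{n,\delta}\big(\Psi,\psi_{c(e)}(\xi_e)\big)\longrightarrow\E\big[\Psi\cdot(\mathcal M^r\psi^\circ)_j\big].
\end{equation}
Each term on the left is non-negative by Lemma~\ref{lem:FKG}(b). This proves \eqref{pos}.

\emph{The scaling identity.} Write the density of $\E^{n,\delta}$ as $e^{-\mathcal E}$, and let $\mathcal Z=\sum_e\xi_e\cdot\nabla_{\xi_e}$ generate dilations of the space of flows. Integration by parts gives $\E^{n,\delta}[\mathcal Z\Psi]=\Cov^{n,\delta}(\Psi,\mathcal Z\mathcal E)$ for smooth $\Psi$ with $\Psi$ and $\mathcal Z\Psi$ bounded. Here
\[
\mathcal Z\mathcal E=2\sum_e\big(\varsigma_{c(e)}(\xi_e)+\delta|\xi_e|^2\big).
\]
Take $\Psi=\varsigma_j(\xi_j)$, for which $\mathcal Z\Psi=2s_j^2/(1+s_j^2)^2\le\frac12$. Its covariance with every term of $\mathcal Z\mathcal E$ is non-negative, by Lemma~\ref{lem:FKG}(b). We may therefore discard terms to obtain, for $n\geq r_1$,
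\[
\sum_{r=0}^{r_1}\ \sum_{e\in\mathcal D_j^r}\Cov^{n,\delta}\big(\varsigma_j(\xi_j),\varsigma_{c(e)}(\xi_e)\big)\le\frac14 .
\]
Use \eqref{limcov}, sum over $j$ and let $r_1\to\infty$. This gives $\sum_{r\ge0}\langle\varsigma^\circ,\mathcal M^r\varsigma^\circ\rangle\le\frac34$, and the terms are non-negative. In particular, $\|\mathcal M^r\varsigma^\circ\|^2=\langle\varsigma^\circ,\mathcal M^{2r}\varsigma^\circ\rangle\to0$.
\end{proof}

\begin{prop}\label{prop:gap}
The norm of $\mathcal M$ on $H_0$ is strictly less than $1$.
\end{prop}

\begin{proof}
Call this norm $\lambda$, and suppose that $\lambda\ge1$.

\emph{Step 1: a positive eigenvector.} By the Stone--Weierstrass theorem, the Gaussians $e^{-q'}$ with $q'$ positive definite span a dense subspace of the even functions in $C_0(\R^2)$. Hence the triples $\psi^\circ$, with $\psi_j\in\mathcal P$, span a dense subspace of $H_0$. Choose one whose projections $\psi^\pm$ onto the eigenspaces of $\pm\lambda$ in $H_0$ are not both zero. Divide \eqref{pos} by $\lambda^r$, and let $r\to\infty$ through even and through odd values. This gives
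\[
\E[\Psi\cdot(\psi^+_j\pm\psi^-_j)]\ge0\qquad\text{for all monotone }\Psi .
\]
Taking $\Psi=\psi_j$ and summing over $j$ yields $\|\psi^+\|^2\ge\|\psi^-\|^2$. So $\phi:=\psi^+$ is a non-zero element of $H_0$, with $\mathcal M\phi=\lambda\phi$ and
\begin{equation}\label{phipos}
\E[\Psi\phi_j]\ge0\qquad\text{for all monotone }\Psi\text{ and all }j.
\end{equation}
Also $\lambda<2$. Indeed, by \eqref{forms} we have $\lambda\le2$, and equality would give $\phi_j(\xi_j)=\phi_{j+1}(\xi_{j+1})$ almost everywhere. The components would then be constant, and hence zero.

\emph{Step 2: the longitudinal directions.} Since $\lambda\ge1$ and $\mathcal M^r\varsigma^\circ\to0$, we have $\langle\phi,\varsigma\rangle=0$. By \eqref{sig} and \eqref{phipos}, $\E[\phi_j(1-e^{-\tau s_j^2})]=0$ for all $\tau>0$ and all $j$. Dividing by $\tau$ and letting $\tau\to0$ gives $\E[\phi_js_j^2]=0$. The eigenvalue equation now gives
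\[
\E[\phi_{j+1}s_j^2]+\E[\phi_{j+2}s_j^2]=\lambda\,\E[\phi_js_j^2]=0 .
\]
Both terms are non-negative by \eqref{phipos}. Hence $\E[\phi_js_i^2]=0$ for all $i$ and $j$.

\emph{Step 3: the transverse direction.} By \eqref{phipos}, the quadratic form $\ell\mapsto\E[\phi_j\ell^2]$, defined on the linear forms on $\Pi$, is positive semi-definite. By Step 2, its null space contains $s_1,s_2,s_3$. Taking the scalar product of $\xi_1+\xi_2+\xi_3=0$ with $k_i$ gives
\[
\tfrac{\sqrt3}2(t_{i+1}-t_{i+2})=s_i-\tfrac12(s_{i+1}+s_{i+2}).
\]
So the differences of the $t_i$ also lie in the null space, and $\theta_j:=\E[\phi_jt_i^2]\ge0$ does not depend on $i$. Testing the $j$th eigenvalue equation with $t_j^2$ gives $\lambda\theta_j=\theta_{j+1}+\theta_{j+2}$. Summing, we find $(2-\lambda)\sum_j\theta_j=0$, so each $\theta_j$ vanishes. Thus $\E[\phi_j|\xi_j|^2]=0$.

For $\chi\in C_c^\infty(\R^2)$ and large $C$, both functions $C|\xi_j|^2\pm\chi(\xi_j)$ are convex. By \eqref{phipos}, $\E[\phi_j\chi(\xi_j)]=0$. Therefore $\phi=0$, a contradiction.
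\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
It remains to prove \eqref{ker}. Let $B\in\mathcal H$ solve \eqref{lin}, and put $\psi_j=\hat B_j/\hat A_j$. The real and imaginary parts of $\psi$ lie in $H$, and \eqref{lin} becomes $\psi=\overline{\mathcal M\psi}$. We may treat separately the imaginary part, the real even part and the real odd part of $\psi$.

The imaginary part lies in the kernel of $I+\mathcal M$. By \eqref{forms}, its components sum to zero almost everywhere on $\Pi$. Use $(\xi_1,\xi_2)$ as coordinates, and differentiate once in each, in the sense of distributions. This shows that the third component is affine, and likewise for the others. So $\operatorname{Im}\psi_j=v\cdot\xi+c_j$ with $\sum_jc_j=0$. This gives the first two terms of \eqref{ker}.

The real even part is fixed by $\mathcal M$. On constant triples $\mathcal M$ has eigenvalues $2,-1,-1$, and on $H_0$ it has norm less than $1$. So this part vanishes.

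The real odd part corresponds to a solution $ib$ of \eqref{lin}, with $b$ real and odd. Write $b_j=A_j\phi_j$. On each line parallel to $k_j$, the function $A_j$ is the convolution of $\frac12e^{-|\cdot|}$ with $A_{j+1}A_{j+2}>0$. Hence $|\partial_jA_j|\le A_j$. This justifies an integration by parts along those lines, which gives
\[
\int\big((\partial_jb_j)^2+b_j^2\big)=\int A_j^2(\partial_j\phi_j)^2+\int A_1A_2A_3\,\phi_j^2 .
\]
Multiply $(1-\partial_j^2)b_j=-A_{j+1}b_{j+2}-A_{j+2}b_{j+1}$ by $b_j$, integrate and sum over $j$. We obtain
\[
\sum_j\int A_j^2(\partial_j\phi_j)^2+\int A_1A_2A_3\,(\phi_1+\phi_2+\phi_3)^2=0 .
\]
So $\phi_j$ depends only on $z_j=k_j^\perp\cdot X$, and $\sum_j\phi_j(z_j)=0$ whenever $\sum_jz_j=0$. As before, the $\phi_j$ are affine with a common slope. They are odd, so $\phi_j=tz_j$. This is the third term of \eqref{ker}.
\end{proof}

\section{Conclusion}\label{s:conc}

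We have shown that exact localised dihedral patterns bifurcate from every Turing instability satisfying Hypotheses~\ref{h1} and \ref{h2}, and that they are limits of Galerkin solutions as $N\to\infty$. Their leading-order shape is determined by a single function $\mathcal A$, which is the same for all such systems. The envelopes $A_j$ are not axisymmetric. If they were, they would coincide, and \eqref{amp} would force $s_1^2\hat A_1=s_2^2\hat A_1$.

The condition that $2$ or $3$ divides $m$ is used to remove the first two terms of \eqref{ker} by a rotational symmetry of the lattice. It is also the condition under which the matching equation of \cite{HBL} has non-trivial solutions for $N=1,2$. When $m$ is coprime to $6$, two neutral directions survive, namely translations of the envelope and of the lattice along a mirror line. Theorem~\ref{thm:main} still provides $\D_m$-invariant branches, with groups $\D_{2m}$, $\D_{3m}$ and $\D_{6m}$. To obtain the group $\D_m$ itself by this method, one would have to fix the neutral directions using higher-order terms, which depend on the system. We leave this open.

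We have also not shown that $A$ is the only positive localised solution of \eqref{amp} up to translation. Finally, it remains to decide whether the hexagon branch of Theorem~\ref{thm:main} connects to the snaking branches of \cite{LSAC,XWX}.

\end{document}
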